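\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{cited}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}\def\N{\mathbb{N}}\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\bL{\mathbb{L}}
\def\cC{\mathcal{C}}\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}\def\cO{\mathcal{O}}
\def\fa{\mathfrak{a}}\def\fb{\mathfrak{b}}
\def\bfm{\mathbf{m}}\def\bfd{\mathbf{d}}\def\bfN{\mathbf{N}}
\def\bfe{\mathbf{e}}\def\bfu{\mathbf{u}}
\def\wt{\widetilde}\def\ol{\overline}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}
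\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Poin}{Poin}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title[Components and cohomology of jet schemes]{Rationality of zeta functions for the components and the cohomology of jet schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the generating series enumerating the irreducible components of the jet schemes of a quasi-projective complex scheme is rational. In particular, the number of components of the $m$-th jet scheme is eventually a quasi-polynomial in $m$. This was previously known only for special classes of singularities. We prove the same for the Betti numbers and mixed Hodge numbers of jet schemes and contact loci, and show that the torsion in their cohomology has bounded exponent. There are parallel results for the varieties of subalgebras and ideals of given colength in an algebra over $\C[[t]]$. All these theorems follow from one stabilisation result for the strata into which a principalisation of ideals divides the arc space. Its proof compares different strata by letting two arcs collide.
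\end{abstract}

\maketitle

\section{Introduction}

The $m$-th jet scheme $Z_m$ of a complex scheme $Z$ parametrises the solutions modulo $t^{m+1}$ of the equations defining $Z$. Igusa \cite{Ig} proved that the numbers of solutions of a polynomial congruence modulo $p^m$ have a rational generating function. Denef and Loeser \cite{DL98,DL99} proved the geometric counterpart: the series $\sum_m[Z_m]T^m$ is rational over the localised Grothendieck ring of varieties. Their theorem governs the invariants of $Z_m$ that are additive when a variety is cut into pieces. Two of the most basic invariants are not additive, namely the number of irreducible components and the Betti numbers.

The components have been determined for several classes of singularities, including plane branches \cite{Mo11}, toric surfaces \cite{Mo17} and quasi-ordinary surfaces \cite{CM}. The series enumerating them by level and codimension goes back to Mourtada's thesis. Abdallah, Leyton-\'Alvarez, Mourad and Mourtada \cite{ALMM} recently proved it rational for Newton non-degenerate plane curves. For general hypersurfaces, rationality is known for the series retaining only the components that come from a dlt modification \cite{BBNV}, or only those of top dimension \cite{BLSZ}. The obstacle to counting all components is the \emph{embedded Nash problem} \cite{ELM,BBLFP}: a log resolution provides candidates for the components, but does not say which candidates lie in the closure of others.

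The situation for cohomology is similar. Budur, Fern\'andez de Bobadilla, L\^e and Nguyen \cite{BBLN} constructed a spectral sequence converging to the cohomology of the contact loci of a hypersurface. Its first page can be read off from a resolution, but its differentials are unknown in general. Complete computations exist in special cases, such as hyperplane arrangements \cite{BT} and semihomogeneous singularities \cite{LH}.

In this paper we prove rationality, with no restriction on the singularities, for the series enumerating
\begin{itemize}
\item[(A)] the irreducible components of jet schemes and contact loci,
\item[(B)] their Betti numbers and mixed Hodge numbers,
\item[(C)] the components and Betti numbers of the solution varieties of congruences over $\C[t]$, and
\item[(D)] the components and Betti numbers of varieties of subalgebras and ideals of finite colength.
\end{itemize}

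\subsection{Statement of the results}

Throughout, $X$ is a smooth irreducible quasi-projective complex variety of dimension $n\geq1$, and $X_\infty$ is its set of arcs. A (locally closed) \emph{cylinder} $C\subseteq X_\infty$ is the preimage of a locally closed subset $C_\ell\subseteq X_{\ell-1}$, for some \emph{level} $\ell$. We fix a field $\Bbbk$ and set
$$\Irr(C;y)=\sum_V y^{\codim V},\qquad
\Poin(C;y)=\sum_q\dim H_c^{2n\ell-q}(C_\ell;\Bbbk)\,y^q,$$
where $V$ runs over the irreducible components of $C_\ell$ and codimension is taken in $X_{\ell-1}$. The truncation maps between the jet schemes of $X$ are affine bundles. So these polynomials do not depend on $\ell$, and neither does the torsion subgroup of $H_c^*(C_\ell;\Z)$.

Let $Z\subsetneq X$ be a closed subscheme with ideal $\fa$, and let $W\subseteq Z$ be a closed subset. For $m\geq1$ we consider the cylinders
\begin{align*}
C_m^{\geq}&=\{\gamma\mid\gamma(0)\in W,\ \ord_\gamma\fa\geq m\},\\
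C_m^{=}&=\{\gamma\mid\gamma(0)\in W,\ \ord_\gamma\fa=m\},\\
C_m^{1}&=\{\gamma\mid\gamma(0)\in W,\ f(\gamma)\equiv t^m\bmod t^{m+1}\},
\end{align*}
the last one being defined when $\fa=(f)$. At level $m$, the first is the set of points of $Z_{m-1}$ with centre in $W$. The other two are the contact locus and the restricted contact locus.

Let $\pi:Y\to X$ be a projective log resolution of $\fa$ and of the ideal of $W$ which is an isomorphism over $X\setminus Z$. Let $E_1,\dots,E_r$ be the components of $\pi^{-1}(Z)$, and write
$$\fa\cO_Y=\cO_Y\Big(-\sum N_iE_i\Big),\qquad K_{Y/X}=\sum(\nu_i-1)E_i,\qquad E_I=\bigcap_{i\in I}E_i,$$
with $E_\varnothing=Y$.

\begin{thmx}\label{A}
Let $(C_m)$ be one of the families $(C_m^\geq)$, $(C_m^=)$.
\begin{enumerate}
\item[(a)] There are polynomials $P_I\in\N_0[y,T]$ such that
\begin{equation}\label{eqA}
\sum_{m\geq1}\Irr(C_m;y)T^m=\sum_{I:\,E_I\neq\varnothing}\frac{P_I(y,T)}{\prod_{i\in I}(1-y^{\nu_i}T^{N_i})}.
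\end{equation}
\item[(b)] For large $m$, the number of irreducible components of $C_m$ is a quasi-polynomial in $m$, of degree at most $n-1$ and of period dividing $\mathrm{lcm}(N_1,\dots,N_r)$.
\end{enumerate}
\end{thmx}

The bound on the degree is attained: for $Z=W=\{x_1\cdots x_n=0\}$ the scheme $Z_{m-1}$ has $\binom{m+n-1}{n-1}$ components.

The proof also keeps track of birational types. Let $\{V\}$ denote the class of a variety $V$ in the Burnside ring, the free abelian group on birational classes, and let $\bL=\{\mathbb A^1\}$. Then a formula of the shape \eqref{eqA}, with $y=\bL^{-1}$, holds in the localised Burnside ring when each component $V\subseteq X_{\ell-1}$ is counted with weight $\{V\}\bL^{-n\ell}$. This extends to all components the rationality of the top-dimension zeta function of \cite{BLSZ}.

\begin{example}
For the cusp $x_2^2=x_1^3$ and $W=\{0\}$, the description of the components in \cite{Mo11} gives
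$$\sum_{m\geq1}\Irr(C^\geq_m;y)T^m=y^2T+\frac{y^2T^2+y^3T^3+y^4T^4+y^5T^5}{1-y^5T^6}+\frac{y^5T^6}{(1-y^5T^6)(1-yT)}.$$
The isolated term $y^2T$ is instructive. The set defined by $\ord x_1\geq 2a+1$ and $\ord x_2\geq3a+1$ is a component of $C^\geq_{6a+1}$ for $a=0$, but for no $a\geq1$. We shall see that, along such a progression, a candidate can cease to be a component but can never become one.
\end{example}

Musta\c{t}\u{a} \cite{Mu01} showed that the jet schemes of a locally complete intersection variety are all irreducible if and only if it has rational singularities. For arbitrary varieties we obtain a finite test.

\begin{corollary}\label{irred}
Let $Z=W$ be integral, and choose $\pi$ so that $E_1$ is the only $E_i$ mapping onto $Z$. If $Z_{N_i-1}$ is irreducible for $i=2,\dots,r$, then $Z_m$ is irreducible for all $m$.
\end{corollary}

Our second main result concerns cohomology.

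\begin{thmx}\label{B}
Let $(C_m)$ be one of the families $(C_m^\geq)$, $(C_m^=)$, $(C_m^1)$.
\begin{enumerate}
\item[(a)] There are polynomials $P_I\in\N_0[y,T]$ such that
$$\sum_{m\geq1}\Poin(C_m;y)T^m=\sum_{I:\,E_I\neq\varnothing}\frac{P_I(y,T)}{\prod_{i\in I}(1-y^{2\nu_i}T^{N_i})}.$$
In particular, the sum of the Betti numbers of $C_m$ is eventually a quasi-polynomial in $m$ of degree at most $n-1$.
\item[(b)] There is one positive integer that annihilates the torsion in the compactly supported integral cohomology of every $C_m$.
\item[(c)] For the first two families, the series recording the mixed Hodge numbers of the individual cohomology groups is rational too.
\end{enumerate}
\end{thmx}

For an isolated hypersurface singularity it is conjectured in \cite{BBLN} that the cohomology of $C^1_m$ is, up to a shift, the Floer cohomology of the $m$-th iterate of the monodromy. Under that conjecture Theorem~\ref{B} applies to these Floer groups as well.

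To state the remaining results, call a series in $\Z[y^{\pm1}][[T]]$ \emph{admissible} if it becomes a polynomial in $T$ after multiplication by finitely many factors $1-y^aT^b$, with $a\in\Z$ and $b\geq1$. At $y=1$, the coefficients of an admissible series are eventually quasi-polynomial. Call a sequence of varieties $(V_m)$ \emph{rationally enumerated} if the two series
$$\sum_m\ \sum_{V\text{ component of }V_m}y^{\dim V}T^m,\qquad\sum_{m,q}\dim H^q_c(V_m;\Bbbk)\,y^qT^m$$
are admissible, for every field $\Bbbk$, and one positive integer annihilates the torsion in all the groups $H_c^*(V_m;\Z)$.

\begin{thmx}\label{Cthm}
Given a system of polynomial equations in $n$ unknowns with coefficients in $\C[t]$, the varieties of its solutions in $(\C[t]/(t^m))^n$ are rationally enumerated.
\end{thmx}

\begin{thmx}\label{D}
Let $L$ be a free $\C[t]$-module of finite rank with a bilinear product, and let $\widehat L=L\otimes_{\C[t]}\C[[t]]$. The projective varieties of $\C[[t]]$-subalgebras of colength $m$ in $\widehat L$ are rationally enumerated. So are the varieties of ideals, and the varieties of submodules invariant under a given finite set of endomorphisms of $L$.
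\end{thmx}

Theorem~\ref{D} is a topological analogue of the rationality theorems of Grunewald, Segal and Smith \cite{GSS} for $p$-adic rings and of du Sautoy and Loeser \cite{duSL} in the Grothendieck ring. Taking $L=\C[t,x]/(g)$, with $g$ monic in $x$ and $g(0,x)$ a power of $x$, it covers the punctual Hilbert schemes of the plane curve $g=0$, whether or not the curve is reduced.

\subsection{Method and related work}\label{method}

As in \cite{DL99,ELM}, we partition the arcs according to the vector $v\in\N_0^r$ of their orders of contact with the divisors $E_i$. For an additive invariant each stratum $\cC_v$ contributes independently, and summing geometric series yields a rational function. For our invariants the contribution of $\cC_v$ depends on the way in which the other strata are attached to it. We do not determine these contributions. We prove that they are controlled by data depending \emph{monotonically} on $v$, which therefore stabilise by Hilbert's basis theorem.

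Monotonicity comes from collisions. An arc in $\cC_{v+w}$ is a limit of discs having contact $v$ at one point and contact $w$ at a nearby point. This transports closure relations and cohomology classes from $\cC_v$ to $\cC_{v+w}$.

Collision families of jets are part of the factorisation structures of Beilinson and Drinfeld \cite{BD} and of Kapranov and Vasserot \cite{KV}. The closest earlier use of them that we know is due to Budur \cite{Bu}. By specialising Borel--Moore cycles he constructs a product on the cohomology of the loop space of a smooth affine variety, together with a multiplicative spectral sequence, and he proves finite generation in degree zero for log Calabi--Yau varieties. Our operators $\theta$ are finite-dimensional relatives of his product, and we construct them from scratch. Ordering the strata by means of a relatively ample divisor is an idea from \cite{BBLN}. The appeal to Noetherianity follows the pattern of Evens's proof \cite{Ev} that group cohomology is finitely generated.

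The use of the basis theorem makes Theorems~\ref{A}--\ref{D} ineffective. In particular, we show that the embedded Nash problem for a given singularity has a finite answer, valid for all $m$ at once, but we do not characterise that answer geometrically.

\subsection{Layout and notation}

In Section~\ref{core} we state and prove the stabilisation result, Theorem~\ref{main}. In Section~\ref{apps} we deduce the results stated above. We use the following notation.

\medskip
\begin{tabular}{l|l}
$\N_0$, $[r]$ & the sets $\{0,1,2,\dots\}$ and $\{1,\dots,r\}$\\
$\bfe_i$ & the $i$-th standard basis vector\\
$|v|$, $\supp v$ & the sum $\sum v_i$ and the set $\{i\mid v_i\neq0\}$\\
$v\wedge c$ & the vector with entries $\min\{v_i,c\}$\\
$v\leq w$ & the inequalities $v_i\leq w_i$ for all $i$\\
$E_I^\circ$ & the set $E_I\setminus\bigcup_{i\notin I}E_i$\\
$R$ & the coefficient ring for cohomology, $\Z$ or a field
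\end{tabular}
\medskip

\noindent A cylinder and its image at a sufficiently large level are denoted by the same letter. Manifolds and cohomology refer to the Euclidean topology.

\section{Stabilisation of contact strata}\label{core}

\subsection{The general result}

Let $\fa_1,\dots,\fa_k$ be non-zero ideal sheaves on $X$. Let $\pi:Y\to X$ be a projective birational morphism with $Y$ smooth, and let $E=E_1+\dots+E_r$, $r\geq1$, be a simple normal crossing divisor containing the exceptional locus, such that
$$\fa_j\cO_Y=\cO_Y\Big(-\sum_iN_{ij}E_i\Big),\qquad K_{Y/X}=\sum_i(\nu_i-1)E_i.$$
For $v\in\N_0^r$ put
$$\nu(v)=\sum_i\nu_iv_i,\qquad e(v)=\nu(v)-|v|,\qquad\bfN(v)=\Big(\sum_iN_{ij}v_i\Big)_{j\in[k]}.$$
An arc not contained in $\pi(E)$ lifts uniquely to $Y$. Let $\wt\cC_v\subseteq Y_\infty$ be the set of arcs with order $v_i$ along $E_i$ for all $i$, and let $\cC_v$ be its image in $X_\infty$. If $I=\supp v$ and $S$ is a connected component of $E_I^\circ$, we write $\wt\cC_{v,S}$ and $\cC_{v,S}$ for the parts corresponding to arcs centred on $S$. Let $U_I\to E_I^\circ$ be the fibre product of the line bundles $\cO_Y(E_i)|_{E_I^\circ}$, $i\in I$, with their zero sections removed. It is a principal $(\C^*)^I$-bundle.

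Fix a subset $J\subseteq[k]$, and regard $\N_0^J$ as a subset of $\Z^k$. For $\bfm\in\Z^k$ set
$$K_\bfm=\{\gamma\mid\ord_\gamma\fa_j\geq m_j\text{ for all }j\},\qquad
K'_\bfm=\bigcup_{j\notin J}K_{\bfm+\bfe_j},\qquad C_\bfm=K_\bfm\setminus K'_\bfm.$$
Thus $C_\bfm$ is defined by inequalities for $j\in J$ and by equalities for $j\notin J$. It contains $\cC_v$ if $\bfN(v)-\bfm\in\N_0^J$, and is disjoint from $\cC_v$ otherwise.

For closed semi-algebraic subsets $A'\subseteq A$ of the manifold $M=X_{\ell-1}$ we write
$$\cH^q(A,A')=H^q(M\setminus A',M\setminus A;R)\cong H^{\mathrm{BM}}_{2n\ell-q}(A\setminus A';R).$$
These groups are covariant for inclusions of pairs, fit into long exact sequences for triples, and do not change when the level is raised. By excision they depend only on $A\setminus A'$, so we also denote them by $\cH^q(A\setminus A')$. For a cylinder $C$ and $R=\Bbbk$ we have $\Poin(C;y)=\sum_q\dim\cH^q(C)y^q$. For $R=\Z$, the groups $\cH^*(C)$ and $H_c^*(C_\ell;\Z)$ have isomorphic torsion subgroups.

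\begin{theorem}\label{main}
There is an integer $c\geq1$ with the following properties.
\begin{enumerate}
\item[(i)] Each irreducible component of $C_\bfm$ contains exactly one of the sets $\cC_{v,S}$ as a dense subset. For $\bfd\in\N_0^J$, whether $\cC_{v,S}$ is dense in a component of $C_{\bfN(v)-\bfd}$ depends only on $S$, $v\wedge c$ and $\bfd\wedge c$.
\item[(ii)] There are graded subquotients $Q^*(v,\bfd)$ of $H^*(U_{\supp v};R)$, depending only on $v\wedge c$ and $\bfd\wedge c$, such that every $\cH^q(C_\bfm)$ has a finite filtration with successive quotients
$$Q^{q-2\nu(v)}(v,\bfN(v)-\bfm),\qquad\text{for the $v$ with }\bfN(v)-\bfm\in\N_0^J.$$
\item[(iii)] If $R=\Z$, then $c!$ annihilates the torsion in $\cH^*(C_\bfm)$ for all $\bfm$.
\end{enumerate}
\end{theorem}

The integer $c$ will be supplied by the following standard fact.

\begin{lemma}\label{noether}
Let $H$ be a finitely generated $R$-module, and let $(B_x)_{x\in\N_0^p}$ be submodules with $B_x\subseteq B_{x'}$ whenever $x\leq x'$. Then there is $c$ such that $B_x=B_{x\wedge c}$ for all $x$.
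\end{lemma}

\begin{proof}
The sum $\bigoplus_xB_xz^x$ is a submodule of the Noetherian $R[z_1,\dots,z_p]$-module $H[z_1,\dots,z_p]$. Choose $c$ such that it is generated in degrees at most $(c,\dots,c)$.
\end{proof}

\subsection{Ordering the strata}

Since $X$ is smooth, there is an effective exceptional divisor $\Theta$ on $Y$ such that $-\Theta$ is $\pi$-ample \cite[Lemma~2.62]{KM}. For large $b$, the divisors
$$D_0=b\Theta+E,\qquad D_i=D_0+E_i\quad(i\in[r])$$
are such that every $\cO_Y(-D_j)$ is $\pi$-very ample. The ideals $\fb_j=\pi_*\cO_Y(-D_j)$ then satisfy $\fb_j\cO_Y=\cO_Y(-D_j)$. For an arc $\gamma$ put
$$\omega(\gamma)=(\ord_\gamma\fb_0,\dots,\ord_\gamma\fb_r).$$
All entries are infinite if $\gamma$ lies in $\pi(E)$. On $\cC_v$ the function $\omega$ takes the value $\omega(v)=(a,a+v_1,\dots,a+v_r)$, where $a=\omega_0(v)$ is a linear form in $v$ with positive coefficients. Hence $v\mapsto\omega(v)$ is additive and injective.

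We order $\N_0^r$ by comparing the vectors $\omega(v)$ lexicographically. Each $v$ has finitely many predecessors, and we write $v^+$ for its successor. Set
$$F_v=\{\gamma\mid\omega(\gamma)\geq_{\rm lex}\omega(v)\},\qquad F_v'=\{\gamma\mid\omega(\gamma)>_{\rm lex}\omega(v)\}=F_{v^+}.$$
The set $F_v'$ is the union of the closed cylinders $\{\omega\geq\mathbf a\}$ for the $r+1$ vectors
\begin{equation}\label{lex}
\mathbf a=(\omega_0(v),\dots,\omega_{j-1}(v),\omega_j(v)+1,0,\dots,0),\qquad0\leq j\leq r,
\end{equation}
and $F_v=F_v'\cup\{\omega\geq\omega(v)\}$. So $F_v$ and $F'_v$ are closed cylinders, and $\cC_v=F_v\setminus F_v'$ is locally closed. By Musta\c{t}\u{a}'s formula for the log canonical threshold \cite{Mu02}, the set $\{\ord\fb_0\geq a\}$ has codimension at least $a\cdot\mathrm{lct}(\fb_0)$. Therefore
\begin{equation}\label{codim}
\codim F_v\to\infty\quad\text{as }|v|\to\infty.
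\end{equation}

We need the following description of the map $Y_{\ell-1}\to X_{\ell-1}$.

\begin{cited}[{\cite[Lemma~3.4]{DL99}, \cite[Theorem~6.2]{EM}}]
Let $\ell>2e$. The set of jets in $Y_{\ell-1}$ with order exactly $e$ along $K_{Y/X}$ is a union of fibres of $Y_{\ell-1}\to X_{\ell-1}$. It is a piecewise trivial fibration over its image with fibre $\mathbb A^e$, and two jets in the same fibre agree modulo $t^{\ell-e}$.
\end{cited}

At a large level, $\wt\cC_v$ is the full preimage of $\cC_v$, because $\omega$ determines $v$. It maps onto $\cC_v$ with fibres $\mathbb A^{e(v)}$. Let $I=\supp v$. Recording the centre of a jet and the leading coefficients of the canonical sections of $\cO_Y(E_i)$, $i\in I$, defines an affine bundle $\wt\cC_v\to U_I$. By the theorem this map is constant on the fibres over $\cC_v$, so it induces a map
$$\lambda_v:\cC_v\to U_I.$$

\subsection{Collisions}

Fix a level $\ell$ and let $M=X_{\ell-1}$. Let $s:\cF(X)\to\C$ be the Weil restriction whose fibre over $s$ consists of the morphisms
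$$\Spec\C[t]/\big(t^\ell(t+s)^\ell\big)\to X.$$
It is smooth over $\C$. Its zero fibre is $X_{2\ell-1}$, and the complement of this fibre is $M\times M\times\C^*$. In an analytic chart of $X$, a point near the zero fibre is given by $s$ and by $n$ polynomials in $t$ of degree less than $2\ell$.

For closed algebraic subsets $V,V'\subseteq M$, let $V*V'$ be the zero fibre of the closure of $V\times V'\times\C^*$. If $V$ and $V'$ are of pure codimension, then $V*V'$ is empty or of pure codimension $\codim V+\codim V'$ in $X_{2\ell-1}$. The operation $*$ respects inclusions and finite unions.

\begin{lemma}\label{super}
At any sufficiently large level,
$$K_\bfm*K_{\bfm'}\subseteq K_{\bfm+\bfm'},\qquad F_v*F_w\subseteq F_{v+w},\qquad(F_v'*F_w)\cup(F_v*F_w')\subseteq F'_{v+w}.$$
\end{lemma}

\begin{proof}
Let $\fb$ be an ideal and $0\leq a,a'\leq\ell$. The condition that $\gamma^*\fb$ be divisible by $t^a(t+s)^{a'}$ is closed on $\cF(X)$. Hence
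$$\{\ord\fb\geq a\}*\{\ord\fb\geq a'\}\subseteq\{\ord\fb\geq a+a'\}.$$
This gives the first inclusion. The others follow from the description \eqref{lex}, as the lexicographic order is compatible with addition.
\end{proof}

The next proposition contains the geometry of the proof. Given $v,w\in\N_0^r$ and a large level $\ell$, we put
$$\cG=(\cC_v\times\cC_w\times\C^*)\ \cup\ \cC_{v+w}\ \subseteq\cF(X),$$
where $\cC_{v+w}$ is taken in the zero fibre.

\begin{proposition}\label{collide}
Let $I=\supp v$.
\begin{enumerate}
\item[(a)] The set $\cG$ is a complex submanifold of codimension $\nu(v+w)$, and $s$ is a submersion on it.
\item[(b)] The set $\cC_v$ is a complex submanifold of codimension $\nu(v)$. The map $\lambda_v$ is a holomorphic submersion and induces an isomorphism in cohomology. In particular, each $\cC_{v,S}$ is irreducible.
\item[(c)] If $\supp w\subseteq I$, then the map $\kappa:\cG\to U_I$ given by $\lambda_{v+w}$ on the zero fibre and by $(\gamma,\gamma',s)\mapsto s^{-w}\cdot\lambda_v(\gamma)$ elsewhere is holomorphic. Here $s^{-w}=(s^{-w_i})_{i\in I}\in(\C^*)^I$.
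\item[(d)] Let $S$ and $S'$ be connected components of $E_I^\circ$ and $E^\circ_{\supp(v+w)}$ with $S'\subseteq\ol S$. Then $\cC_{v+w,S'}\subseteq\ol{\cC_{v,S}}*\ol{\cC_w}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\rho:\cF(Y)\to\cF(X)$ be induced by $\pi$, and let $\wt\cG=\rho^{-1}(\cG)$. This set maps onto $\cG$. It consists of the pairs $(\delta,s)$ for which the ideal of each $E_i$ pulls back under $\delta$ to the ideal generated by $t^{v_i}(t+s)^{w_i}$.

\emph{Step 1: the family upstairs.} Near a point of the zero fibre of $\wt\cG$, choose coordinates on $Y$ that include local equations $y_i$ of the divisors $E_i$ for $i\in\supp(v+w)$. Then $\wt\cG$ is given by
\begin{equation}\label{local}
y_i(t)=t^{v_i}(t+s)^{w_i}u_i(t),\qquad\deg u_i<2\ell-v_i-w_i,\quad u_i(0)\neq0,
\end{equation}
and the other coordinates are unconstrained. So $\wt\cG$ is a submanifold of codimension $|v+w|$ on which $s$ is a submersion; for $s\neq0$ this is clear. Letting $s$ tend to $0$ in \eqref{local}, with all other data fixed, proves (d). Indeed, for small $s\neq0$ the point $\delta(0)$ lies in $E_I^\circ$ and close to $S'$. It therefore lies in $S$, because $E_I$ is smooth.

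\emph{Step 2: the map $\rho|_{\wt\cG}$ has constant rank.} The kernel of $d\rho$ at $(\delta,s)$ is tangent to the fibre of $s$. The tangent space to this fibre is $\delta^*T_Y$, a free module over $\C[t]/(t^\ell(t+s)^\ell)$, and $d\rho$ acts on it by the Jacobian matrix of $\pi$. The determinant of this matrix is $t^{e(v)}(t+s)^{e(w)}$ times a unit. By the elementary divisor theorem, the kernel has dimension $e(v+w)$ and consists of multiples of $t^{\ell-e(v)}(t+s)^{\ell-e(w)}$. For large $\ell$ such vectors are tangent to $\wt\cG$, which proves the claim.

\emph{Step 3: lifting convergent sequences.} Let $g_0=(\gamma_0,0)\in\cG$, and let $g_p=(\gamma_p,s_p)$, $p\geq1$, be points of $\cG$ converging to $g_0$. Represent all the $\gamma_p$ by polynomials of degree less than $2\ell$ in a chart of $X$. For large $p$ they define holomorphic maps from a small closed disc $\Delta$ to $X$, converging uniformly to $\gamma_0$.

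Let $b_0,\dots,b_N$ be generators of $\fb_0$ near $\gamma_0(0)$. Over a neighbourhood of this point they embed $Y$ in $X\times\mathbb P^N$. Put $a=\omega_0(v)$ and $a'=\omega_0(w)$. We may assume that $b_0\circ\gamma_0$ vanishes to order exactly $a+a'$ at $0$ and has no other zero in $\Delta$. By Rouch\'e's theorem, $b_0\circ\gamma_p$ has exactly $a+a'$ zeros in $\Delta$ for large $p$. On the other hand, every $b_j\circ\gamma_p$ is divisible by $t^a(t+s_p)^{a'}$, since $g_p\in\cG$. Hence the functions $(b_j/b_0)\circ\gamma_p$ are holomorphic on $\Delta$. They converge uniformly on $\partial\Delta$, and so on $\Delta$.

Thus the lifts $\Delta\to Y$ of the $\gamma_p$ converge uniformly to the lift of $\gamma_0$. They define points of $\wt\cG$ above the $g_p$. These converge to a point $\wt g_0$ above $g_0$ that does not depend on the sequence.

\emph{Step 4: conclusion.} By Step 3, every neighbourhood of $\wt g_0$ in $\wt\cG$ maps onto a neighbourhood of $g_0$ in $\cG$. By Step 2 and the rank theorem, $\cG$ is a submanifold near $g_0$, of codimension $|v+w|+e(v+w)=\nu(v+w)$. By Step 1, $s$ is a submersion there. Taking $w=0$, we see that each $\cC_v$ is a submanifold of codimension $\nu(v)$. This gives (a) away from the zero fibre as well.

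Comparing ranks and dimensions, we find that $\wt\cG\to\cG$ and $\wt\cC_v\to\cC_v$ are surjective submersions. Hence $\lambda_v$ is a holomorphic submersion. In the coordinates \eqref{local}, the map $\kappa\circ\rho$ is given by $\delta(0)$ and the $u_i(0)$, and (c) follows.

Finally, a surjective holomorphic submersion $\phi$ with fibres $\C^e$ satisfies $\mathrm R\phi_!R\cong R[-2e]$, by the trace map. By Poincar\'e duality it induces an isomorphism in cohomology. This applies to $\wt\cC_v\to\cC_v$ and to $\wt\cC_v\to U_I$, and completes the proof of (b).
\end{proof}

\subsection{Irreducible components}

\begin{proposition}\label{mono}
Let $v,w,S,S'$ be as in Proposition~\ref{collide}(d), and let $\bfd\leq\bfd'$ be elements of $\N_0^J$. If $\cC_{v,S}$ is not dense in a component of $C_{\bfN(v)-\bfd}$, then $\cC_{v+w,S'}$ is not dense in a component of $C_{\bfN(v+w)-\bfd'}$.
\end{proposition}

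\begin{proof}
As $C_\bfm$ is open in $K_\bfm$, we may replace the sets $C_\bfm$ by the sets $K_\bfm$. By assumption there is an irreducible closed set $V$ with
$$\cC_{v,S}\subseteq V\subseteq K_{\bfN(v)-\bfd},\qquad\codim V<\nu(v).$$
Proposition~\ref{collide}(d) and Lemma~\ref{super} give
$$\cC_{v+w,S'}\subseteq V*\ol{\cC_w}\subseteq K_{\bfN(v+w)-\bfd'}.$$
The set in the middle has pure codimension $\codim V+\nu(w)$. This is smaller than the codimension $\nu(v+w)$ of $\cC_{v+w,S'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(i)]
By \eqref{codim}, a dense subset of $C_\bfm$ is covered by finitely many of the sets $\cC_{v,S}$. These are disjoint, irreducible and locally closed, which gives the first assertion.

Now fix $I$ and $S$. For $v$ with support $I$, let $B_{(v,\bfd)}$ be $0$ if $\cC_{v,S}$ is dense in a component of $C_{\bfN(v)-\bfd}$, and $R$ otherwise. By Proposition~\ref{mono}, with $S'=S$, this family increases with $(v,\bfd)$. Apply Lemma~\ref{noether}, shifting the indices $v_i$, $i\in I$, by one. There are only finitely many pairs $(I,S)$.
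\end{proof}

\subsection{Cohomology}

By Proposition~\ref{collide}(b), the Thom isomorphism and $\lambda_v^*$ give an identification
\begin{equation}\label{thom}
\cH^{q}(\cC_v)=H^{q-2\nu(v)}(U_I;R),\qquad I=\supp v.
\end{equation}
The right-hand sides form a finitely generated graded $R$-module which, up to the shift, depends only on $I$.

Fix $w$ with $\cC_w\neq\varnothing$, and let $\Gamma=\ol{\cC_w}\subseteq M$. The set $\cF_+=s^{-1}(\R_{\geq0})\subseteq\cF(X)$ is a manifold with boundary $X_{2\ell-1}$ and interior $M\times M\times\R_{>0}$. Given closed semi-algebraic sets $A\subseteq M$ and $B\subseteq X_{2\ell-1}$, we say that $B$ \emph{receives} $A$ if
$$\widehat A=(A\times\Gamma\times\R_{>0})\cup B$$
is closed in $\cF_+$. This relation is compatible with finite unions and intersections. For algebraic sets it holds whenever $A*\Gamma\subseteq B$.

Suppose that $A'\subseteq A$ and $B'\subseteq B$, that $B$ receives $A$, and that $B'$ receives $A'$. With $q'=q+2\nu(w)$, we define $\theta$ as the composite
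\begin{align*}
\cH^q(A,A')&\longrightarrow H^{q'}\big(M^2\setminus(A'\times\Gamma),\,M^2\setminus(A\times\Gamma)\big)\\
&\ \cong\ H^{q'}(\cF_+\setminus\widehat{A'},\,\cF_+\setminus\widehat A)\longrightarrow\cH^{q'}(B,B').
\end{align*}
The first arrow is the cross product with the fundamental class of $\Gamma$ in $H^{2\nu(w)}(M,M\setminus\Gamma)$, followed by excision. The isomorphism holds because every open subset of $\cF_+$, being a manifold with boundary, is homotopy equivalent to its interior. The last arrow is restriction to the boundary. Each of the three maps commutes with inclusions of pairs, and hence so does $\theta$.

\begin{lemma}\label{identity}
Suppose that $\supp w\subseteq I=\supp v$, that $A\setminus A'=\cC_v$ and that $B\setminus B'=\cC_{v+w}$. Under \eqref{thom}, the map $\theta$ is the identity of $H^*(U_I;R)$.
\end{lemma}

\begin{proof}
The set $\widehat A\setminus\widehat{A'}$ is the disjoint union of $\cG_+=\cG\cap\cF_+$ and $\cC_v\times(\Gamma\setminus\cC_w)\times\R_{>0}$. We have $\Gamma\setminus\cC_w\subseteq F'_w$, and $F_v*F_w'$ is disjoint from $\cC_{v+w}$ by Lemma~\ref{super}. So the second set is closed in $\widehat A\setminus\widehat{A'}$. As it does not meet the boundary, we may delete it before restricting to the boundary.

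By Proposition~\ref{collide}(a), the remaining set $\cG_+$ is a submanifold with complex normal bundle, transversal to the boundary. Under the Thom isomorphisms, $\theta$ therefore becomes
$$H^*(\cC_v)\to H^*(\cC_v\times\cC_w\times\R_{>0})\cong H^*(\cG_+)\to H^*(\cC_{v+w}),$$
where the first map is pullback along the projection. On the interior of $\cG_+$, the map $\kappa$ of Proposition~\ref{collide}(c) is homotopic to $(\gamma,\gamma',s)\mapsto\lambda_v(\gamma)$. For $\alpha\in H^*(U_I)$, the class $\lambda_v^*\alpha$ is thus sent to $\kappa^*\alpha\in H^*(\cG_+)$. Its restriction to the boundary is $\lambda_{v+w}^*\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(ii) and (iii)]
Write $K=K_\bfm$ and $K'=K'_\bfm$, and put
$$A_v=K'\cup(K\cap F_v),\qquad A'_v=K'\cup(K\cap F_v').$$
Then $A_v\setminus A_v'=\cC_v\cap C_\bfm$. Inclusions of pairs give a commutative square
\begin{equation}\label{square}
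\begin{array}{ccl}
\cH^*(A_v,K')&\xrightarrow{\ \iota\ }&\cH^*(K,K')=\cH^*(C_\bfm)\\[2pt]
{\scriptstyle\sigma}\big\downarrow&&\qquad\big\downarrow\\[2pt]
\cH^*(A_v,A_v')&\xrightarrow{\ \tau\ }&\cH^*(K,A_v').
\end{array}
\end{equation}
Let $\Phi_v$ be the image of $\iota$. These submodules form a decreasing filtration with $\Phi_0=\cH^*(C_\bfm)$. It is finite in each degree by \eqref{codim}, since $\cH^q(A_v,K')=0$ for $q<2\codim F_v$. By the exact sequence of the triple $(K,A_v',K')$, the kernel of the right-hand arrow is $\Phi_{v^+}$. Hence $\Phi_v/\Phi_{v^+}$ is isomorphic to the image of $\tau\sigma$.

This image is zero unless $\bfd=\bfN(v)-\bfm$ lies in $\N_0^J$. In that case we use \eqref{thom} to regard
$$\mathsf I(v,\bfd)=\operatorname{im}\sigma,\qquad\mathsf K(v,\bfd)=\ker\tau$$
as graded submodules of $H^*(U_I;R)$, where $I=\supp v$. Then
$$\Phi_v/\Phi_{v^+}\cong Q(v,\bfd):=\mathsf I(v,\bfd)\big/\big(\mathsf I(v,\bfd)\cap\mathsf K(v,\bfd)\big),$$
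with a shift of degree by $2\nu(v)$.

We claim that, for $v$ with fixed support $I$, both $\mathsf I$ and $\mathsf K$ increase with $(v,\bfd)$. We may assume $E_I\neq\varnothing$. Increasing $\bfd$ enlarges each of the sets $K,K',A_v,A_v'$. This gives a morphism between the corresponding squares \eqref{square} which is the identity on $\cH^*(\cC_v)$. Next let $\supp w\subseteq I$. We have $\Gamma\subseteq K_{\bfN(w)}\cap F_w$. So, by Lemma~\ref{super}, each of the four sets attached to $(v,\bfm)$ is received by the corresponding set attached to $(v+w,\bfm+\bfN(w))$. Thus $\theta$ is a morphism from the square for $(v,\bfd)$ to the square for $(v+w,\bfd)$. By Lemma~\ref{identity} it is the identity on the lower left corner. In both cases the image of $\sigma$ and the kernel of $\tau$ can only grow, which proves the claim. Lemma~\ref{noether} now gives (ii).

For (iii), let $R=\Z$, and let $\cH_a\subseteq\cH^*(C_\bfm)$ be the subgroup annihilated by $a!$. Put
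$$\mathsf I_a(v,\bfd)=\sigma\big(\iota^{-1}(\cH_a)\big)\subseteq H^*(U_I;\Z).$$
The morphisms of squares just constructed show that this family increases with $(v,\bfd,a)$. By Lemma~\ref{noether} we may enlarge $c$ so that $\mathsf I_a(v,\bfd)=\mathsf I_c(v,\bfd)$ for all $a\geq c$ and all $(v,\bfd)$. Now $\tau(\mathsf I_a)$ is the image of $\Phi_v\cap\cH_a$ in $\Phi_v/\Phi_{v^+}$. So $\cH_c\subseteq\cH_a$ have the same graded pieces for a filtration that is finite in each degree, and are therefore equal.
\end{proof}

For $R=\Q$, the maps in \eqref{square} are morphisms of mixed Hodge structures. So is the identification \eqref{thom}, after a Tate twist by $-\nu(v)$. Hence $Q(v,\bfd)$ is a subquotient of the mixed Hodge structure $H^*(U_I;\Q)$, and \emph{part (ii) holds for mixed Hodge structures, with this twist.}

Restricted contact loci require a variant. Suppose that $\fa_1=(f)$ and $1\notin J$. For $m_1\geq1$, let $C^+_\bfm\subseteq C_\bfm$ be the set of arcs for which the coefficient of $t^{m_1}$ in $f(\gamma)$ is real and positive. If $\cC_v\subseteq C_\bfm$, this coefficient equals $f_I(\lambda_v(\gamma))$ on $\cC_v$, for a function $f_I:U_I\to\C^*$ independent of $v$. The function $f_I$ is homogeneous of degree $N_{i1}$ in the $i$-th fibre coordinate. Not all these degrees vanish, so $f_I$ is a submersion. Thus
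$$U_I^+=f_I^{-1}(\R_{>0})\cong f_I^{-1}(1)\times\R_{>0}$$
is a co-oriented real hypersurface in $U_I$ with finitely generated cohomology.

\begin{proposition}\label{plus}
Parts (ii) and (iii) of Theorem~\ref{main} hold for the sets $C_\bfm^+$, with $U_I^+$ in place of $U_I$ and $2\nu(v)+1$ in place of $2\nu(v)$.
\end{proposition}

\begin{proof}
Let $K_\bfm^+\subseteq K_\bfm$ be the closed subset on which the coefficient lies in $\R_{\geq0}$, and intersect all four sets in \eqref{square} with it. If $f(\gamma)=t^{m_1}(t+s)^Nu(t)$, then the coefficient of $t^{m_1}$ is $s^Nu(0)$, and $u(0)$ depends continuously on $(\gamma,s)$. So $K^+_{\bfm+\bfN(w)}$ receives $K_\bfm^+$.

The strata are now the manifolds $\lambda_v^{-1}(U_I^+)$. They have the cohomology of $U_I^+$, by the argument at the end of Step~4 restricted over $U_I^+$. In Lemma~\ref{identity}, the manifold $\cG_+$ is replaced by $\cG_+\cap\kappa^{-1}(U_I^+)$. This is again a co-oriented submanifold transversal to the boundary, because $\kappa$ is a submersion on each fibre of $s$. The homotopy used there stays in $U_I^+$, which is stable under $(\R_{>0})^I$. The rest of the proof is unchanged.
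\end{proof}

\subsection{Generating functions}

\begin{corollary}\label{admissible}
For all $\bfm_0,\bfu\in\Z^k$, the series
$$\sum_{m\geq0}\Irr(C_{\bfm_0+m\bfu};y)T^m\quad\text{and}\quad\sum_{m\geq0}\Poin(C_{\bfm_0+m\bfu};y)T^m$$
are admissible.
\end{corollary}

\begin{proof}
Consider the pairs $(v,m)\in\N_0^{r+1}$ for which $\bfd=\bfN(v)-\bfm_0-m\bfu$ lies in $\N_0^J$ and for which $v\wedge c$ and $\bfd\wedge c$ have prescribed values. They are the lattice points of a rational polyhedron. Their generating function is therefore rational, with denominator a product of factors of the form $1-(\text{monomial})$; see \cite[Chapter~4]{St}.

By Theorem~\ref{main}, each of our two series is a finite $\Z[y]$-linear combination of sums of $y^{\nu(v)}T^m$, respectively $y^{2\nu(v)}T^m$, over such sets. So it becomes a polynomial after multiplication by factors $1-y^aT^b$ with $a,b\geq0$, not both zero. The factors with $b=0$ may be omitted, since multiplication by a non-zero polynomial in $y$ does not change the degree in $T$.
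\end{proof}

For the same reason, a series $G\in\Z[y^{\pm1}][[T]]$ is admissible as soon as $gG$ is admissible for some non-zero $g\in\Z[y^{\pm1}]$. Admissibility is also preserved by the substitutions $y\mapsto y^{-1}$ and $T\mapsto y^aT$.

\section{Applications to jet schemes and to algebras}\label{apps}

\subsection{Jet schemes and contact loci}

In this section we prove Theorems~\ref{A} and~\ref{B} and Corollary~\ref{irred}. We may assume $W\neq\varnothing$. Take $k=2$, $\fa_1=\fa$, and let $\fa_2$ be the ideal of $W$. Then $C_{(m,1)}$ equals $C_m^\geq$ if $J=\{1,2\}$, and $C_m^=$ if $J=\{2\}$. If $\fa=(f)$, rescaling $t$ by positive reals identifies $C^+_{(m,1)}$ with $C_m^1\times\R_{>0}$, so that
$$\cH^q(C^+_{(m,1)})\cong\cH^{q+1}(C_m^1).$$
Theorem~\ref{B}(b) now follows from Theorem~\ref{main}(iii) and Proposition~\ref{plus}.

Write $N(v)=\sum N_iv_i$, and recall that all $N_i$ are positive. The vector $\bfd=\bfN(v)-(m,1)$ has entries $d=N(v)-m$ and $d_2=\sum_iN_{i2}v_i-1$. The condition $d_2\geq0$ and the number $\min\{d_2,c\}$ are determined by $\bar v=v\wedge(c+1)$. Theorem~\ref{main}(i) thus gives
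$$\sum_{m\geq1}\Irr(C_m;y)T^m=\sum_{v}\ \sum_{0\leq d<N(v)}\epsilon(\bar v,\min\{d,c\})\,y^{\nu(v)}T^{N(v)-d},$$
for certain non-negative integers $\epsilon$. They vanish if $E_{\supp v}=\varnothing$, and for the family $(C_m^=)$ they also vanish unless $d=0$.

First consider the terms with $d\geq c$, which occur only for $J=\{1,2\}$. For such a term $N(v)\geq c$. So $\epsilon(\bar v,c)$ is also the number of components that $v$ contributes to the single cylinder $C_{(0,1)}$. This number is non-zero for only finitely many $v$. Hence these terms add up to a polynomial.

Now fix $d<c$ and $\bar v$, and let $I=\{i\mid\bar v_i=c+1\}$. If $I$ is empty there is at most one term. Otherwise the condition $d<N(v)$ holds automatically, and the terms add up to
$$\frac{\epsilon(\bar v,d)\,y^{\nu(\bar v)}T^{N(\bar v)-d}}{\prod_{i\in I}(1-y^{\nu_i}T^{N_i})}.$$
This proves Theorem~\ref{A}(a). Part (b) follows on setting $y=1$, because $E_I\neq\varnothing$ implies $|I|\leq n$.

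For the version in the Burnside ring, note that at level $\ell$ the variety $\wt\cC_{v,S}$ is birational both to $\cC_{v,S}\times\mathbb A^{e(v)}$ and to $S\times\mathbb A^{n\ell-|v|-\dim S}$. Hence
$$\{\cC_{v,S}\}\bL^{-n\ell}=\{S\}\bL^{-\dim S}\cdot\bL^{-\nu(v)},$$
and the same summation applies.

To prove Theorem~\ref{B}(a), we use Theorem~\ref{main}(ii) and Proposition~\ref{plus}. We replace $y^{\nu(v)}$ by $y^{2\nu(v)}$, and $\epsilon$ by the Poincar\'e polynomial of $Q(v,\bfd)$, multiplied by $y^2$ in the case of $C_m^1$. The terms with $d\geq c$ again add up to a polynomial, because $\cH^*(C_{(0,1)})$ is finite-dimensional. For Theorem~\ref{B}(c) we use instead the polynomial recording the Hodge numbers of $Q(v,\bfd)$ in each degree, in two further variables $z_1,z_2$. The factors of the denominator become $1-(y^2z_1z_2)^{\nu_i}T^{N_i}$. \qed

\begin{proof}[Proof of Corollary~\ref{irred}]
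Take $k=1$, $\fa_1=\fa$ and $J=\{1\}$, and let $i\geq2$. The arcs in $\cC_{\bfe_i}$ are centred on $\pi(E_i)\neq Z$, whereas the irreducible scheme $Z_{N_i-1}$ maps onto $Z$. So $\cC_{\bfe_i}$ is not dense in a component of $C_{N_i}$. By Proposition~\ref{mono}, with $S=E_i^\circ$, no set $\cC_{v,S'}$ with $v_i\geq1$ is dense in a component of any $C_m$. Every component of $Z_m$ therefore comes from a multiple of $\bfe_1$, and so dominates $Z$. Only one component does so, since $Z_m$ is an affine bundle over the smooth locus of $Z$.
\end{proof}

\subsection{Congruences over $\C[t]$}\label{tdep}

In this section we prove Theorem~\ref{Cthm}. More generally, let $\fa_1,\dots,\fa_k$ be non-zero ideals on $X\times\mathbb A^1$, and define $C_\bfm\subseteq X_\infty$ by means of their orders along the graphs $(\gamma(t),t)$.

We apply Section~\ref{core} to $X\times\mathbb A^1$, with the extra condition that the last coordinate have order exactly $1$. Call the resulting cylinders $C'_\bfm$. At a large level $\ell$, the map $(\phi,\gamma)\mapsto(\gamma\circ\phi,\phi)$ is an isomorphism
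$$\mathrm{Aut}\big(\C[t]/(t^\ell)\big)\times C_\bfm\to C'_\bfm,$$
and the first factor is isomorphic to $\C^*\times\C^{\ell-2}$. Hence
$$\Irr(C'_\bfm;y)=y\Irr(C_\bfm;y),\qquad\Poin(C'_\bfm;y)=y^2(1+y)\Poin(C_\bfm;y),$$
and the integral cohomology of $C_\bfm$ is, up to a shift, a direct summand of that of $C'_\bfm$. So Corollary~\ref{admissible} and the bound on torsion also hold for ideals depending on $t$.

Now take $X=\mathbb A^n$, $k=1$ and $J=\{1\}$, with $\fa_1$ generated by the given equations; we may assume that they are not all zero. At level $m$ the cylinder $C_m$ is the solution variety. Passing from codimensions to dimensions is a substitution that preserves admissibility. \qed

\subsection{Subalgebras and ideals}

In this section we prove Theorem~\ref{D}. Let $L=\C[t]^h$, with product $\beta$, and let $V_m$ be the variety of subalgebras of colength $m$ in $\widehat L$. As in \cite{GSS,duSG}, we describe a lattice $\Lambda\subseteq\widehat L$ as the span of the rows $\Xi_1,\dots,\Xi_h$ of a matrix $\Xi$. Its colength is $\ord\det\Xi$, and a row vector $x$ lies in $\Lambda$ if and only if $x\adj(\Xi)\equiv0\bmod\det\Xi$.

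Let $X$ be the space of $h\times h$ matrices and $\fa_1=(\det\Xi)$. Let $\fa_2$ be generated by $\det\Xi$ and the entries of all the vectors $\beta(\Xi_a,\Xi_b)\adj(\Xi)$. With $J=\{2\}$, the cylinder $C=C_{(m,m)}$ of Section~\ref{tdep} consists of the ordered bases of the members of $V_m$. For ideals we replace $\beta(\Xi_a,\Xi_b)$ by the products of $\Xi_a$ with the basis vectors of $L$. For submodules we replace it by the images of $\Xi_a$ under the given endomorphisms. The rest of the argument is the same in the three cases.

Let $\ell>m$, so that $t^\ell\widehat L\subseteq t\Lambda$ for all $\Lambda\in V_m$. At level $\ell$, the set $C$ consists of the $h$-tuples in $\Lambda/t^\ell\widehat L$ that project to a basis of $\Lambda/t\Lambda$. It is thus an affine bundle of rank $h(h\ell-m)-h^2$ over the frame bundle of the vector bundle $\Lambda/t\Lambda$ on $V_m$. In particular the components of $C$ and of $V_m$ correspond, and
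\begin{equation}\label{irrD}
\Irr(C;y)=\sum_{V\text{ component of }V_m}y^{hm-\dim V}.
\end{equation}

There are exact sequences of vector bundles on $V_m$
$$0\to\Lambda/t\Lambda\to\widehat L/t\Lambda\to\widehat L/\Lambda\to0,\qquad0\to\widehat L/\Lambda\xrightarrow{\ t\ }\widehat L/t\Lambda\to\widehat L/t\widehat L\to0.$$
The last bundle is trivial, so all Chern classes of $\Lambda/t\Lambda$ vanish. Let $P$ be the bundle of its unitary frames, for some Hermitian metric. The generators of $H^*(\mathrm U(h);\Z)$ transgress to the Chern classes, and so they extend to $P$. By the Leray--Hirsch theorem,
$$H^*(P;R)\cong H^*(V_m;R)\otimes H^*(\mathrm U(h);R).$$
The space $P$ is compact, and the full frame bundle is homeomorphic to $P\times\R^{h^2}$. Hence $\cH^q(C)\cong H_{2hm+h^2-q}(P;R)$. This gives
\begin{equation}\label{poinD}
\Poin(C;y)=y^{2hm}\prod_{j=1}^h(1+y^{2j-1})\cdot\sum_q\dim H^q(V_m;\Bbbk)\,y^{-q}.
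\end{equation}
It also shows that an integer annihilating the torsion of $\cH^*(C)$, for $R=\Z$, annihilates that of $H^*(V_m;\Z)$. Theorem~\ref{D} now follows from \eqref{irrD}, \eqref{poinD} and Section~\ref{tdep}, together with the remarks after Corollary~\ref{admissible}. \qed

\end{document}
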